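# Homeomorphic and bi-Lipschitz equivalent complex singularities with different links

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fantini and Pichon proved that an isolated complex surface singularity determines its link topologically, and left open whether this holds in higher dimension. We show that it fails in every dimension n ≥ 3. In dimension three it fails even for bi-Lipschitz equivalent cones over a smooth surface. We also give two bi-Lipschitz equivalent toric cones that have homeomorphic links but are not subanalytically homeomorphic. In particular, bi-Lipschitz equivalence of complex analytic germs does not imply subanalytic bi-Lipschitz equivalence.

## 1. Introduction

For two complex analytic germs with isolated singularities, consider three conditions.

- **(S)** The germs are subanalytically homeomorphic.
- **(L)** Their links are homeomorphic.
- **(T)** The germs are homeomorphic.

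One has (S) ⇒ (L), and the conical structure theorem gives (L) ⇒ (T). The problem is whether the converses hold.

**Previous results.** Saeki [Sae] proved that the embedded topological type of an isolated hypersurface singularity determines its link. Fantini and Pichon [FP, Theorems A and B] proved that the three conditions are equivalent for surfaces, the implication (L) ⇒ (S) being due to Trotman. They state the higher-dimensional case as open in [FP, Remark 2.3].

Counterexamples were known for real germs. Those to (T) ⇒ (L) go back to Milnor [M1] and King [Ki]. Koike, Loi, Paunescu and Shiota [KLPS, §3] showed that bi-Lipschitz equivalence of real definable germs does not imply definable bi-Lipschitz equivalence. In the positive direction, Valette [Va] proved that semialgebraically bi-Lipschitz equivalent germs have bi-Lipschitz equivalent links.

We disprove both converses for complex germs. Throughout, "bi-Lipschitz" refers to the Euclidean (outer) distance.

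**Theorem 1.** For every n ≥ 3 and every K there are K normal isolated singularities of complex dimension n that are pairwise homeomorphic and whose links are pairwise non-homeomorphic. They are cyclic quotients of hypersurface singularities of type A.

Thus (T) ⇒ (L) holds exactly in dimensions at most two. In dimension three, even a bi-Lipschitz homeomorphism does not rescue either converse.

**Theorem 2.** There is a smooth simply connected projective surface with two projective embeddings whose affine cones are bi-Lipschitz homeomorphic and have non-homeomorphic links.

**Theorem 3.** Let 𝔽₁ be the blow-up of ℙ² at a point, with line class ℓ and exceptional class E. The affine cones over its embeddings by 10ℓ − 6E and 18ℓ − 14E are bi-Lipschitz homeomorphic and have homeomorphic links. Their germs at the vertex are not subanalytically homeomorphic.

**Method.** The starting point is the idea of Fernandes, Jelonek and Sampaio [FJS], which extends [BFSV]. They vary the polarization of a projective manifold and observe that the links of the cones are sphere bundles. The pigeonhole principle makes many of these links diffeomorphic, and coning gives bi-Lipschitz maps.

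We run this argument with h-cobordism in place of diffeomorphism. An h-cobordism still identifies the cones, while Reidemeister torsion can distinguish the links, as in [M1]. Theorem 1 uses the pigeonhole argument on bundles. Theorems 2 and 3 use the change of polarization.

## 2. Four lemmas

Manifolds and h-cobordisms are smooth. The first lemma extends [FJS, Proposition 2.6], by a device that goes back to Siebenmann and Sullivan [SS].

**Lemma 2.1.** Let X, X′ be Euclidean cones over closed submanifolds L, L′ of unit spheres, of dimension at least 5. If L and L′ are h-cobordant, there is a bi-Lipschitz homeomorphism (X,0) → (X′,0).

*Proof.* Let W be the h-cobordism. Since χ(S¹) = 0, the Whitehead torsion of W × S¹ vanishes. The s-cobordism theorem gives a diffeomorphism L × S¹ → L′ × S¹ that commutes up to homotopy with the projections to S¹. It lifts to a diffeomorphism L × ℝ → L′ × ℝ commuting with translation by 1.

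Identifying (x,s) with 2ˢx, we obtain a diffeomorphism Φ: X∖0 → X′∖0 with Φ(2x) = 2Φ(x). Put Φ(0) = 0. Then |Φ(x)| ≤ C|x| for some C, and Φ is Lipschitz on the compact shell ½ ≤ |x| ≤ 2.

Given x ≠ y with |y| ≤ |x|, rescale by a power of 2 so that 1 ≤ |x| ≤ 2. If |y| ≥ ½, both points lie in the shell. Otherwise |Φ(x) − Φ(y)| ≤ 3C ≤ 6C|x − y|. So Φ is Lipschitz, and the same argument applies to Φ⁻¹. ∎

**Lemma 2.2.** Subanalytically homeomorphic isolated algebraic singularities with non-simply-connected links of dimension at least 5 have PL homeomorphic links.

*Proof.* A link has a smooth triangulation that is semialgebraic, for instance Whitney's, which is given by nearest-point projection from a polyhedron. So a small closed neighbourhood of the singular point is semialgebraically a cone on this triangulation.

Let φ be the homeomorphism. Choose such neighbourhoods U, U′ with φ(U) ⊂ U′. Triangulate U′ subanalytically, with φ(U) a subcomplex and 0 a vertex. Subanalytically homeomorphic compact polyhedra are PL homeomorphic [SY]. Hence these two complexes are PL homeomorphic to the cones on the two links. In both cases 0 goes to the cone point, which is the only non-manifold point. So both links are PL homeomorphic to the simplicial link of 0. ∎

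**Lemma 2.3.** Let N₀ ⊂ int N be compact connected 2n-manifolds, n ≥ 3, whose inclusion is a homotopy equivalence. Suppose that N₀ has only handles of index at most n, that ∂N is connected, and that π₁∂N → π₁N is an isomorphism. Then C = N ∖ int N₀ is an h-cobordism.

*Proof.* Dually, N₀ is built on ∂N₀, and N on C, with handles of index at least n ≥ 3. So all the inclusions induce isomorphisms on π₁. Excision gives H\_\*(C,∂N₀;ℤπ₁) = 0, and duality gives H\_\*(C,∂N;ℤπ₁) = 0. ∎

Let ω be a unitary character of π₁L with H\_\*(L;ℂ\_ω) = 0. Write τ\_ω(L) for the absolute value of the Reidemeister torsion [M2], normalized so that a circle C has torsion |ω(C) − 1|. It is invariant under homeomorphisms [Ch].

**Lemma 2.4.** Let ω have odd order. Suppose that the closed manifold L has a Morse–Bott function whose critical manifolds are tori, on each of which ω is nontrivial. Suppose that the critical circles have orientable negative bundles. Then H\_\*(L;ℂ\_ω) = 0 and

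$$\tau_\omega(L)=\prod_{\text{critical circles }C}|\omega(C)-1|^{(-1)^{\operatorname{ind}C}}.$$

*Proof.* Filter L by sublevel sets. Each relative chain complex is that of a critical torus, shifted by the index. Its coefficients are ω twisted by the orientation character of the negative bundle, which is still a nontrivial character. So each such complex is acyclic. A torus of dimension at least 2 has torsion 1, by the product formula. The result follows from multiplicativity of torsion. ∎

## 3. Proof of Theorem 1

### 3.1. The singularities

Fix n ≥ 3 and put h = ⌈n/2⌉. Let r be a large prime and G the group of r-th roots of unity. On ℂⁿ⁺¹ set

$$f=\sum_{i=1}^h u_iv_i\quad(n\text{ odd}),\qquad f=x^r+\sum_{i=1}^h u_iv_i\quad(n\text{ even}).$$

A *weight* q consists of q₁,…,q\_h ∈ (ℤ/r)^× with product 1, together with an arbitrary q₀ ∈ (ℤ/r)^× when n is even. There are (r−1)^⌊n/2⌋ weights. Let g ∈ G act by

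$$u_i\mapsto g^{q_i}u_i,\qquad v_i\mapsto g^{-q_i}v_i,\qquad x\mapsto g^{q_0}x .$$

This action preserves f and is free away from 0. So X\_q = f⁻¹(0)/G is a normal isolated singularity. Its link L\_q is the quotient of the link of f. The latter is simply connected [M3], so π₁L\_q = G.

Let N\_q be the quotient by G of the intersection of f⁻¹(1) with a large closed ball. Then ∂N\_q ≅ L\_q and π₁∂N\_q = π₁N\_q = G. The standard description of this Milnor fibre [M3, §9] gives a subspace K\_q ⊂ N\_q whose inclusion is a homotopy equivalence.

- For n odd, its universal cover is the sphere {v = ū, |u| = 1}. So K\_q is an n-dimensional lens space.
- For n even, its universal cover is {xʳ ∈ [0,1], v = ū, |u|² = 1 − xʳ}. This is the join Sⁿ⁻¹ ∗ G. It consists of r discs gΔ, the Lefschetz thimbles of the function x, with common boundary Sⁿ⁻¹.

Let K₁ correspond to the weight with all entries 1. Since q₁⋯q\_h = 1, there is a G-map of degree one between the spheres S²ʰ⁻¹ with weights (1,…,1) and (q₁,…,q\_h); see [M2, §12]. For n even, take its join with the identity of G. In both cases we obtain a homotopy equivalence

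$$\phi_q:K_1\to N_q$$

inducing the identity of G.

### 3.2. A bundle determines the h-cobordism class

We attach to q an oriented vector bundle ξ\_q over K₁.

Suppose n is odd. A map from a closed connected n-manifold to a 2n-manifold, n ≥ 3, that is onto on π₁ is homotopic to an embedding [Hae]. Deform φ\_q to an embedding in int N\_q, and let ξ\_q be its normal bundle.

Suppose n is even. Then put ξ\_q = φ\_q\*TN\_q.

**Proposition 3.1.** If ξ\_q ≅ ξ\_{q′}, then L\_q and L\_{q′} are h-cobordant.

*Proof.* For n odd, Lemma 2.3 shows that both links are h-cobordant to the sphere bundle of ξ\_q.

Let n be even. Then K\_q has a neighbourhood N₀ = T ∪ (one n-handle), where T is a tubular neighbourhood of the lens space M = Sⁿ⁻¹/G. The core of the handle is the part of a thimble outside T. Its attaching sphere projects to M by the universal covering map. By Lemma 2.3, it suffices to embed N₀ in int N\_{q′} by a homotopy equivalence.

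The n-th homology of the universal cover of N₀ consists of the cycles Σc\_g gΔ with Σc\_g = 0. For g ≠ g′, the cycle gΔ − g′Δ is a vanishing sphere, with self-intersection 2(−1)^{n/2}. By polarization, the intersection form is

$$(c,d)\mapsto(-1)^{n/2}\sum_g c_gd_g .$$

This description does not depend on q. So the homotopy equivalence φ: N₀ → N\_{q′} obtained from φ\_{q′}φ\_q⁻¹ preserves the intersection forms of the universal covers.

By hypothesis φ also preserves the oriented tangent bundle. By Smale–Hirsch theory it is homotopic to an orientation-preserving immersion. Since (n−1) + n < 2n, general position and shrinking T let us assume that the immersion embeds T. We may also assume that it sends the core of the handle to a framed immersed disc Δ′ in the exterior of T, with transverse double points. This exterior has fundamental group G.

Lift Δ′ to the universal cover and put λ(g) = Δ′·gΔ′ ∈ ℤ. For g = 1, use the parallel copy given by the framing. Then λ(g) = λ(g⁻¹). For g ≠ 1, the number λ(g) is the coefficient of {g,g⁻¹} in Wall's self-intersection invariant μ(Δ′). Also λ(1) = 2μ₁, where μ₁ is the coefficient of 1 [Wa, §5].

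The immersion changes the intersection number of the cycles c and d by

$$\sum_{g,g'}c_gd_{g'}\lambda(g^{-1}g').$$

This change is zero because φ is an isometry. Taking c = d = 1 − g gives λ(g) = 2μ₁ for every g.

Push a fibre Sⁿ of ∂T → M slightly into the exterior of T. This gives a framed embedded sphere S that is null-homotopic in N\_{q′}. Suitably oriented, a lift of S has intersection number 1 with every gΔ′, because each boundary g∂Δ′ projects to Sⁿ⁻¹ with degree one.

Tube Δ′ to −μ₁ parallel copies of S, counted with orientation. This changes every λ(g) by −2μ₁, so the new framed disc has μ = 0. By the Whitney trick [Wa, Theorem 5.2], it is regularly homotopic, relative to its boundary, to a framed embedded disc. Together with T it gives an embedding of N₀. This embedding is homotopic to φ, since S is null-homotopic. ∎

### 3.3. Torsion

**Proposition 3.2.** If L\_q and L\_{q′} are homeomorphic, there are a permutation ρ and an element c ∈ (ℤ/r)^× such that q′ᵢ = ±c·q\_{ρ(i)} for 1 ≤ i ≤ h.

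*Proof.* The action of G on the link of f extends to the action of the torus (S¹)ʰ⁺¹ given by

$$u_i\mapsto s^rs_iu_i,\qquad v_i\mapsto s_i^{-1}v_i,\qquad x\mapsto sx .$$

Choose an invariant function whose critical sets are nondegenerate orbits [Was]. It descends to L\_q. Each orbit is connected and G acts freely on it. So a nontrivial character ω of G is nontrivial on each critical torus in L\_q.

The characters by which the torus acts on the coordinates are pairwise linearly independent. Hence the one-dimensional orbits in the link are exactly the 2h unit circles in the uᵢ- and vᵢ-axes. Along each of them, the identity component of the stabilizer fixes no nonzero normal vector. So these circles are critical, and their negative bundles admit complex structures. Writing z = ω(e^{2πi/r}), Lemma 2.4 gives

$$\tau_\omega(L_q)=\prod_{i=1}^h\bigl|z^{\,q_i^{-1}}-1\bigr|^2 .$$

By Franz's independence lemma [M2, §12], these numbers, for all ω ≠ 1, determine the unordered list of the qᵢ up to signs. A homeomorphism preserves them up to the automorphism it induces on G. This automorphism accounts for c. ∎

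### 3.4. Counting

Let k be the rank of ξ\_q, so k = n or 2n. By obstruction theory, the number of oriented rank-k bundles over K₁ is at most

$$\prod_{i=1}^n\bigl|H^i(K_1;\pi_iBSO(k))\bigr|\le C_n\,r^{\lfloor n/4\rfloor},$$

with Cₙ independent of r. Indeed, K₁ is the standard n-skeleton of BG. The stable groups πᵢBSO are ℤ for 4 | i and finite 2-groups otherwise. The only unstable group that occurs is πₙBSO(n) for n odd, and it is finite.

By the pigeonhole principle, there is a set 𝒮 of weights with isomorphic bundles ξ\_q and

$$|\mathcal S|\ge \frac{(r-1)^{\lfloor n/2\rfloor}}{C_n\,r^{\lfloor n/4\rfloor}} .$$

This tends to infinity with r. By Proposition 3.1 and Lemma 2.1, the germs X\_q with q ∈ 𝒮 are all homeomorphic.

Fix q ∈ 𝒮, and count the q′ ∈ 𝒮 with L\_{q′} homeomorphic to L\_q. In Proposition 3.2 we must have cʰ = ±1. So there are at most 2h·2ʰ·h! possibilities for (q′₁,…,q′\_h).

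When n is even we must also bound the choices of q′₀. Stably, TN\_q is the flat bundle associated with the representation ℂⁿ⁺¹. Therefore

$$p_1(\xi_q)=q_0^2+2\sum_{i=1}^hq_i^2\in H^4(K_1;\mathbb Z)=\mathbb Z/r .$$

This class is constant on 𝒮, so each (q′₁,…,q′\_h) allows at most two values of q′₀.

Thus each homeomorphism type of link occurs in 𝒮 a number of times bounded independently of r. Letting r → ∞ proves Theorem 1. ∎

## 4. Two circle bundles over one four-manifold

The singularities X\_q are only weighted cones, so Lemma 2.1 gives no metric information about them. Theorem 2 requires links that are circle bundles of very ample line bundles. We first find numerical conditions under which two circle bundles are h-cobordant but not homeomorphic. We use Kreck's modified surgery [Kr], following the approach of Ottenburger [Ot] to circle bundles over S² × S².

**Proposition 4.1.** Let B be a closed simply connected oriented 4-manifold with b = b₂(B) ≡ 2 mod 4. Let e, e′ ∈ H²(B;ℤ) be primitive, and suppose that w₂(B) differs from 0, e and e′ modulo 2. Suppose that

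$$\sigma(B)=10k,\qquad e^2=4k,\qquad e'^2=3k,\qquad 5\nmid k,$$

where σ is the signature. Then the circle bundles L, L′ with Euler classes 5e, 5e′ are h-cobordant and not homeomorphic.

*Proof.* Let G be generated by ζ = e^{2πi/5}, and put Λ = ℤ[G]. Let E, E′ be the disc bundles with Euler classes e, e′. Their boundaries are simply connected, because e and e′ are primitive.

Let g ∈ G act on E by the scalar g, and on E′ by the scalar g³. Then L = ∂E/G and L′ = ∂E′/G, which identifies both fundamental groups with G. The fibre of L represents ζ, and the fibre of L′ represents ζ².

The Gysin sequence gives H²(L) = H²(B)/⟨5e⟩ and H²(∂E) = H²(B)/⟨e⟩, and likewise for e′. We omit pullbacks from the notation.

Let a ∈ H¹(BG;ℤ/5) satisfy a(ζ) = 1. Let x ∈ H²(BG;ℤ) be the generator that pulls back to e on L. On L′ we then have 3x = e′, that is, x = 2e′. For y, z ∈ H²(B), integration over the fibre gives

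$$\langle ayz,[L]\rangle=y\cdot z,\qquad \langle ayz,[L']\rangle=2\,y\cdot z\pmod 5. \tag{1}$$

Similarly, ap₁ evaluates to zero on both manifolds, since p₁(B) = 30k.

**Step 1: L and L′ are not homeomorphic.** Let t, t′ be the classes of the fibres. Apply Lemma 2.4 to the pullback of a Morse function on B. This gives τ\_ω(L) = |ω(t) − 1|^{b+2} for ω ≠ 1, and likewise for L′. So a homeomorphism must send t to t′^{±1}.

Let a₀ ∈ H¹(L;ℤ/5) take the value 1 on t. Its Bockstein is βa₀ = ±e, so ⟨a₀(βa₀)²,[L]⟩ = e² mod 5. The corresponding number for (L′,t′) is e′². A homeomorphism would therefore give 4k ≡ ±3k mod 5, which is false.

**Step 2: matching the cohomology.** Let Q be the intersection form on V = H²(B;ℤ/5). Since b is even, Q and 2Q have the same discriminant and are isometric. Moreover 2Q(2e′,2e′) = 24k = Q(e,e) ≠ 0 in ℤ/5. By Witt's theorem there is ψ ∈ GL(V) with

$$2Q(\psi y,\psi z)=Q(y,z),\qquad \psi(e)=2e'. \tag{2}$$

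Taking determinants gives 2ᵇ(det ψ)² = 1. Since b ≡ 2 mod 4, we get det ψ = ±2.

Choose integral bases (e,y₁,…,y\_{b−1}) and (e′,y′₁,…,y′\_{b−1}) of H²(B), with y₁ ≡ w₂ mod (2,e) and y′₁ ≡ w₂ mod (2,e′). In these bases, the map V/⟨e⟩ → V/⟨e′⟩ induced by ψ has determinant ±1. After changing the sign of y′₁ if necessary, the determinant is 1.

The reduction SL\_{b−1}(ℤ) → SL\_{b−1}(ℤ/10) is onto. So the matrix of this map lifts to a matrix in SL\_{b−1}(ℤ) that is the identity modulo 2. Change the y′ᵢ by this matrix and add suitable multiples of e′. We then have y′ᵢ ≡ ψ(yᵢ) mod 5, and still y′₁ ≡ w₂ mod (2,e′).

The universal covers and the classes yᵢ, y′ᵢ define maps

$$L\longrightarrow P=BG\times(\mathbb{CP}^\infty)^{b-1}\longleftarrow L'.$$

Both are isomorphisms on π₁ and π₂. By (1) and (2), they give the same characteristic numbers auv for all u, v ∈ H²(P;ℤ).

**Step 3: a bordism.** Give L and L′ Spinᶜ structures with first Chern classes y₁ and y′₁. The remaining data define elements of Ω₅^{Spinᶜ}(P₀), where P₀ = BG × (ℂP^∞)^{b−2}.

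The groups Ω\_j^{Spinᶜ} for j = 0,…,5 are ℤ, 0, ℤ, 0, ℤ², 0, and the odd homology of P₀ is killed by 5. By the Atiyah–Hirzebruch spectral sequence, Ω₅^{Spinᶜ}(P₀) is a finite 5-group. It therefore equals the localization of Ω₅^{SO}(P) at 5, because BSpinᶜ → BSO × ℂP^∞ is an equivalence away from 2.

Only H₅(P;ℤ) and H₁(P;Ω₄^{SO}) = ℤ/5 contribute to this localization. By the Künneth formula, the first is detected by the numbers auv. The second is generated by S¹ × ℂP², on which ap₁ equals 3. So the numbers auv and ap₁ detect the bordism class, and L and L′ are bordant.

Let W be a bordism. By surgery below the middle dimension [Kr], we may assume that W is connected and that W → BSpinᶜ × P₀ is an isomorphism on π₁ and π₂. Then so are the inclusions of L and L′ in W.

**Step 4: the intersection form of W.** Both (W,L) and (W,L′) are 2-connected. By duality, their homology and cohomology, with any coefficients, are concentrated in degree 3. Hence H = H₃(W,L;Λ) is stably free and is perfectly paired with H₃(W,L′;Λ) [Wa, §2]. After connected sums with S³ × S³, the module H is free.

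The group π₃W maps onto both relative groups, by the relative Hurewicz theorem and the isomorphisms on π₂. So the kernel of either map is the radical of the equivariant intersection form on π₃W. This form therefore induces a nonsingular skew-hermitian form λ on H. The Hurewicz map π₃W → H₃(W̃) is onto, since W̃ is simply connected. So the multisignature of λ is the G-signature of W̃.

We claim that it vanishes. Close up W̃ with E and E′. Since H₃(E) = H₃(E′) = 0, Novikov additivity shows that the G-signature is unchanged. For g = e^{iθ} ≠ 1, the fixed set consists of two copies of B. Their normal rotation angles are θ and 3θ, and they contribute with opposite signs.

By the G-signature theorem [AS, §6], the first copy contributes, up to a universal sign,

$$\bigl\langle\coth(e+i\theta/2)\,(1+p_1/3),[B]\bigr\rangle=-i\cot\frac\theta2\,\Bigl(\sigma(B)-\frac{e^2}{\sin^2(\theta/2)}\Bigr).$$

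Put R\_j(θ) = cot(θ/2)·(10 − j/sin²(θ/2)). We must show that R₄(θ) = R₃(3θ). With κ = cot(2π/5), we have

$$\cot\frac\pi5=(2+\sqrt5)\kappa,\qquad \sin^{-2}\frac\pi5=2+\frac2{\sqrt5},\qquad \sin^{-2}\frac{2\pi}5=2-\frac2{\sqrt5}.$$

Substituting gives

$$R_4\Bigl(\frac{2\pi}5\Bigr)=-\kappa\Bigl(4+\frac6{\sqrt5}\Bigr)=-R_3\Bigl(\frac{4\pi}5\Bigr),\qquad R_4\Bigl(\frac{4\pi}5\Bigr)=\kappa\Bigl(2+\frac8{\sqrt5}\Bigr)=R_3\Bigl(\frac{2\pi}5\Bigr).$$

Since R\_j is odd and 2π-periodic, the claim follows.

**Step 5: surgery to an h-cobordism.** As |G| is odd, every element of Λ that is skew under the involution has the form ν − ν̄. So λ admits a quadratic refinement and defines an element of L₆ʰ(Λ).

For a group of odd order, the kernel of the multisignature on L₆ᵖ(Λ) is the image of L₆(ℤ) = ℤ/2 [Bak; HT, §10]. Here Lʰ = Lᵖ, because the reduced projective class group of ℤ[ℤ/5] is zero. The skew form underlying the generator of L₆(ℤ) is hyperbolic. Hence, after further connected sums with S³ × S³, the form λ has a hyperbolic basis αᵢ, βᵢ.

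Represent the αᵢ by immersed 3-spheres. Their self-intersection invariants lie in Λ/{ν + ν̄} and satisfy μ − μ̄ = λ(αᵢ,αᵢ) = 0. As |G| is odd, each μ is a multiple of the identity element, and can be removed by adding a local double point. The Whitney trick now gives disjoint embedded spheres. Their normal bundles are trivial, since π₂SO(3) = 0.

Let W′ be the result of surgery on these spheres. Its fundamental group is still G. Up to homotopy, the trace Z of the surgeries is both W ∪ (4-cells) and W′ ∪ (3-cells). So H\_\*(Z,L;Λ) is free on the βᵢ, in degree 3. Its map to H\_\*(Z,W′;Λ) is given by intersection with the αᵢ, and is an isomorphism. Thus H\_\*(W′,L;Λ) = 0. By duality, W′ is an h-cobordism. ∎

## 5. Proof of Theorem 2

We need a projective surface satisfying the hypotheses of Proposition 4.1, with 5e and 5e′ very ample. Its signature must be positive and comparable to the degrees of these two embeddings. We use an abelian cover branched over lines, in the manner of Hirzebruch [Hir].

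### 5.1. The arrangement

Put d = 192. Choose 387 distinct points p₁,…,p\_d, q₁,…,q\_d, o₁, o₂, o₃ in ℙ² satisfying two conditions.

**(a)** Each line pᵢq\_j contains no other chosen point, and no three of these lines meet outside the chosen points.

**(b)** The points impose independent conditions on forms of degree 27.

Both conditions are Zariski open. Condition (b) holds for general points, since these forms make up a space of dimension 406. Condition (a) holds for the configuration in the next proof. So general points satisfy both.

Let Y be the blow-up of ℙ² at the 387 points. Let Dᵢⱼ be the strict transform of the line pᵢq\_j. Then D = ΣDᵢⱼ is a normal crossing divisor made of d² rational (−1)-curves. Put U = Y∖D and m = (d−1)². The exceptional curves are not part of D.

**Lemma 5.1.** The group π₁U is isomorphic to ℤᵐ and is generated by meridians of the Dᵢⱼ.

*Proof.* The configurations satisfying (a) form a connected set, over which the pairs (Y,D) form a locally trivial family. So we may use any one of them.

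Take algebraically independent real numbers a₁ < … < a\_d and b₁ < … < b\_d. Use the lines y = aᵢs + b\_j in the (s,y)-plane. Here q\_j = (0,b\_j), the point pᵢ is at infinity with slope aᵢ, and o₁, o₂, o₃ are general. Three lines are concurrent exactly when the corresponding points (aᵢ,b\_j) are collinear. This happens only if they share the index i or share the index j, so (a) holds.

For real s the punctures in the y-line are real. Use the contractible set {s real, Im y < 0} as base point. Take the standard meridians reached from it, oriented so that the product of consecutive ones, from left to right, encircles those punctures.

Let γᵢⱼ and γ′ᵢⱼ be these meridians at s = ε and s = −ε, for small ε > 0. The γᵢⱼ generate π₁U, by the Zariski–van Kampen theorem. When s passes a double point, the two meridians involved commute, and each line keeps its meridian. For j < l, the lines (i,j) and (k,l) cross at positive s if i > k, and at negative s if i < k. Thus, for j < l,

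$$[\gamma_{ij},\gamma_{kl}]=1\ \ (i>k),\qquad[\gamma'_{ij},\gamma'_{kl}]=1\ \ (i<k). \tag{3}$$

The exceptional curve over q\_j has the coordinate w = (y − b\_j)/s. Near this curve, U retracts onto the w-sphere minus {a₁,…,a\_d}, and the base point can be taken at w = ∞. Both γ₁ⱼ⋯γᵢⱼ and γ′ᵢⱼ⋯γ′₁ⱼ become the vertical line through ∞ that passes just to the right of aᵢ, with the same orientation. Hence

$$A_{ij}:=\gamma_{1j}\cdots\gamma_{ij}=\gamma'_{ij}\cdots\gamma'_{1j},\qquad A_{dj}=1. \tag{4}$$

For large s, the punctures with the same index i are consecutive. Their product is a meridian of the exceptional curve over pᵢ. So

$$\gamma_{i1}\cdots\gamma_{id}=1. \tag{5}$$

Let j < l. We claim that Aᵢⱼ commutes with A\_{kl} for all i and k.

- If i ≥ k, apply (3) to Aᵢⱼ⁻¹ = γ\_{i+1,j}⋯γ\_{dj} and A\_{kl} = γ\_{1l}⋯γ\_{kl}.
- If i ≤ k, apply (3) to Aᵢⱼ = γ′ᵢⱼ⋯γ′₁ⱼ and A\_{kl}⁻¹ = γ′\_{dl}⋯γ′\_{k+1,l}.

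So the subgroups Γ\_j = ⟨γ₁ⱼ,…,γ\_{dj}⟩ commute with each other. By (5), each Γ\_j lies in the subgroup generated by the others, so it is also abelian. Therefore π₁U is abelian. By (4) and (5), it is generated by the m elements γᵢⱼ with i ≠ k and j ≠ l, for any fixed k and l.

Let fᵢⱼ be a linear form defining the line pᵢq\_j. For i ≠ k and j ≠ l, the function

$$u_{ij}=\frac{f_{ij}f_{kl}}{f_{il}f_{kj}} \tag{6}$$

has divisor Dᵢⱼ + D\_{kl} − D\_{il} − D\_{kj} on Y. The winding numbers of these functions are dual to our m generators. Hence π₁U ≅ ℤᵐ. ∎

### 5.2. The surface

Let π: B → Y be the normal branched cover corresponding to the subgroup 2π₁U. It has degree 2ᵐ.

Let Y\_{kl} be the complement in Y of all the curves D\_{kj} and D\_{il}. These open sets cover Y, because each point lies on at most two components of D. On Y\_{kl}, the function (6) is regular, with divisor Dᵢⱼ. Over Y\_{kl}, the cover is

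$$\{z_{ij}^2=u_{ij}\ :\ i\ne k,\ j\ne l\}\subset Y_{kl}\times\mathbb C^m. \tag{7}$$

This is smooth, since D has normal crossings. So B is a smooth projective surface.

The fundamental group of π⁻¹U is generated by the γᵢⱼ². These are meridians of ramification curves and become trivial in B. Hence B is simply connected.

Let ν be the number of nodes of D. From K\_B = π\*(K\_Y + D/2) and additivity of the Euler characteristic,

$$K_B^2=2^m\Bigl(K_Y^2-\frac54d^2+\frac\nu2\Bigr),\qquad \chi(B)=2^m\Bigl(\chi(Y)-d^2+\frac\nu4\Bigr).$$

Since 3σ = K² − 2χ, we obtain

$$\sigma(B)=2^m\Bigl(\sigma(Y)+\frac{d^2}4\Bigr)=2^m(-386+9216)=10k,\qquad k=883\cdot2^m .$$

Here 5 ∤ k and 4 | σ(B). The identity χ(B) + σ(B) = 4χ(𝒪\_B) then gives b₂(B) ≡ 2 mod 4.

### 5.3. The two polarizations

Let ℓ be the line class on Y. For a subset S of the chosen points, let E\_S be the sum of the corresponding exceptional curves. Let E be the sum of all of them.

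Choose subsets S and S′ with 59 and 71 elements, each containing o₂ but not o₁. Put

$$A=64\ell-E-E_S,\qquad A'=57\ell-E-E_{S'} .$$

Then

$$A^2=4096-387-3\cdot59=4\cdot883,\qquad A'^2=3249-387-3\cdot71=3\cdot883 .$$

So e = π\*A and e′ = π\*A′ satisfy e² = 4k and e′² = 3k.

The exceptional curves over o₁ and o₂ miss D, so they lift to (−1)-curves C₁, C₂ in B. Both e and e′ have degree 1 on C₁, so they are primitive. Both have degree 2 on C₂, while w₂(B)·C₂ = 1. So w₂(B) differs from 0, e and e′ modulo 2.

**Lemma 5.2.** The classes 5e and 5e′ are very ample.

*Proof.* By (b), the ideal sheaf of any subset T of the chosen points is 28-regular. Hence 28ℓ − E\_T is globally generated. The systems |ℓ| and |28ℓ − E| together embed Y, so 29ℓ − E is very ample. It follows that A and A′ are very ample.

Let 𝒜 be 5A or 5A′. For i ≠ k and j ≠ l, the class 𝒜 − D\_{il} − D\_{kj} has degree at least 283 and multiplicities between 0 and 10. So it is a sum of ten classes 28ℓ − E\_T and a nonnegative multiple of ℓ. In particular it is globally generated.

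Given y ∈ Y\_{kl}, we can therefore choose a section s of 𝒜 that vanishes on D\_{il} + D\_{kj} but not at y. The rational section zᵢⱼ·π\*s of π\*𝒜 is regular, because its square is. So each coordinate zᵢⱼ in (7) is a ratio of sections of π\*𝒜 whose denominator does not vanish on π⁻¹(y). Together with the sections pulled back from Y, these separate points and tangent vectors of B. ∎

*Proof of Theorem 2.* Let X and X′ be the affine cones over the embeddings of B by 5e and 5e′. Their links are the circle bundles with Euler classes −5e and −5e′. Proposition 4.1, applied to −e and −e′, shows that these links are h-cobordant and not homeomorphic. By Lemma 2.1, X and X′ are bi-Lipschitz homeomorphic. ∎

By Lemma 2.2, there is no subanalytic homeomorphism between the germs (X,0) and (X′,0).

## 6. Proof of Theorem 3

We use two published results.

**Hambleton–Su** [HS, Theorem 3.1 and its topological version in §3]. Consider closed orientable 5-manifolds M such that π₁M = ℤ/2 acts trivially on π₂M, the group H₂(M) is torsion free, w₂(M) ≠ 0, and the universal cover is spin. Let Σ ⊂ M be a characteristic submanifold, dual to the generator of H¹(M;ℤ/2). These manifolds are classified up to diffeomorphism by the rank of H₂ and the class ±[Σ] ∈ Ω₄^{Pin⁺}. They are classified up to homeomorphism by the same data in Ω₄^{TopPin⁺}.

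**Kirby–Taylor** [KT, §§5 and 9]. One has Ω₄^{Pin⁺} ≅ ℤ/16, and the K3 surface represents 8. Also Ω₄^{TopPin⁺} ≅ ℤ/8 ⊕ ℤ/2.

Let B be a closed Spinᶜ 4-manifold with determinant line bundle ξ, and put c = c₁(ξ). The real projectivization M of ξ is the circle bundle with Euler class 2c. If η is its tautological real line bundle, then ξ pulls back to 2η. So TM ⊕ 2η inherits a spin structure.

Let Σ be the zero set of a transverse section of η. Then TΣ ⊕ 3 det TΣ is spin, and this is the Pin⁺ structure on the characteristic submanifold. The construction also applies to bordisms, so it defines a homomorphism

$$\Theta:\Omega_4^{\mathrm{Spin}^c}\to\Omega_4^{\mathrm{Pin}^+}=\mathbb Z/16 .$$

For the K3 surface with ξ trivial, Σ is the K3 surface itself. Hence Θ[K3,0] = 8.

On 𝔽₁ take c = 5ℓ − 3E and c′ = 9ℓ − 7E. Both are primitive, very ample, and congruent to w₂ modulo 2. The links M, M′ in Theorem 3 are diffeomorphic to the circle bundles with Euler classes 2c, 2c′.

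They have fundamental group ℤ/2. It acts trivially on π₂, because the deck transformation lies in a circle action. By the Gysin sequence, they have H₂ = ℤ, nonzero w₂, and spin universal covers. So the classification applies.

Classes in Ω₄^{Spinᶜ} are determined by (σ,c²). Here σ = 0, c² = 16 and c′² = 32. Therefore

$$[\mathbb F_1,c]=[K3,0]+16[\mathbb{CP}^2,\ell],\qquad[\mathbb F_1,c']=2[\mathbb F_1,c].$$

The Pin⁺ invariants of M and M′ are thus 8 and 0. Both vanish in Ω₄^{TopPin⁺}, which has exponent 8. So M and M′ are homeomorphic and not diffeomorphic.

We finish as in [KLPS, §3]. Homeomorphic closed smooth 5-manifolds are bi-Lipschitz homeomorphic, by Sullivan's theorem [Su]. Radial extension makes the cones bi-Lipschitz homeomorphic, as in [FJS].

If the germs were subanalytically homeomorphic, Lemma 2.2 would make M and M′ PL homeomorphic. A PL 5-manifold has a unique smoothing up to diffeomorphism, so M and M′ would be diffeomorphic. This contradiction proves Theorem 3. ∎

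**Remark.** In all three theorems the homeomorphisms can be chosen to preserve the complex orientations, so the oriented equivalences of [FP, Theorem A] fail as well. In Theorem 2, and in Theorem 1 for n even, the h-cobordisms are oriented. In the other cases complex conjugation reverses the orientation of the germ, and we compose with it if necessary.

## References

[AS] M. Atiyah, I. Singer, *The index of elliptic operators III*, Ann. of Math. 87 (1968).

[Bak] A. Bak, *The computation of even dimension surgery groups of odd torsion groups*, Comm. Algebra 6 (1978).

[BFSV] L. Birbrair, A. Fernandes, J. E. Sampaio, M. Verbitsky, *Multiplicity of singularities is not a bi-Lipschitz invariant*, Math. Ann. 377 (2020).

[Ch] T. Chapman, *Topological invariance of Whitehead torsion*, Amer. J. Math. 96 (1974).

[FJS] A. Fernandes, Z. Jelonek, J. E. Sampaio, *Bi-Lipschitz equivalent cones with different degrees*, arXiv:2309.07078.

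[FP] L. Fantini, A. Pichon, *Topological and bilipschitz types of complex surface singularities and their links*, arXiv:2501.03110.

[Hae] A. Haefliger, *Plongements différentiables de variétés dans variétés*, Comment. Math. Helv. 36 (1961).

[Hir] F. Hirzebruch, *Arrangements of lines and algebraic surfaces*, in Arithmetic and Geometry II, Birkhäuser, 1983.

[HS] I. Hambleton, Y. Su, *On certain 5-manifolds with fundamental group of order 2*, Q. J. Math. 64 (2013); arXiv:0903.5244.

[HT] I. Hambleton, L. Taylor, *A guide to the calculation of the surgery obstruction groups for finite groups*, in Surveys on Surgery Theory 1, Princeton, 2000.

[Ki] H. King, *Real analytic germs and their varieties at isolated singularities*, Invent. Math. 37 (1976).

[KLPS] S. Koike, T. L. Loi, L. Paunescu, M. Shiota, *Directional properties of sets definable in o-minimal structures*, arXiv:1003.0244.

[Kr] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).

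[KT] R. Kirby, L. Taylor, *Pin structures on low-dimensional manifolds*, in Geometry of Low-Dimensional Manifolds 2, Cambridge, 1990.

[M1] J. Milnor, *Two complexes which are homeomorphic but combinatorially distinct*, Ann. of Math. 74 (1961).

[M2] J. Milnor, *Whitehead torsion*, Bull. Amer. Math. Soc. 72 (1966).

[M3] J. Milnor, *Singular Points of Complex Hypersurfaces*, Princeton, 1968.

[Ot] S. Ottenburger, *A classification of 5-dimensional manifolds, souls of codimension two and non-diffeomorphic pairs*, arXiv:1103.0099; see also arXiv:1102.5708.

[Sae] O. Saeki, *Topological types of complex isolated hypersurface singularities*, Kodai Math. J. 12 (1989).

[SS] L. Siebenmann, D. Sullivan, *On complexes that are Lipschitz manifolds*, in Geometric Topology, Academic Press, 1979.

[Su] D. Sullivan, *Hyperbolic geometry and homeomorphisms*, in Geometric Topology, Academic Press, 1979.

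[SY] M. Shiota, M. Yokoi, *Triangulations of subanalytic sets and locally subanalytic manifolds*, Trans. Amer. Math. Soc. 286 (1984).

[Va] G. Valette, *The link of the germ of a semi-algebraic metric space*, Proc. Amer. Math. Soc. 135 (2007).

[Wa] C. T. C. Wall, *Surgery on Compact Manifolds*, 2nd ed., Amer. Math. Soc., 1999.

[Was] A. Wasserman, *Equivariant differential topology*, Topology 8 (1969).
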